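# Sets avoiding squares modulo m: the exponent 7/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m$ be squarefree, and let $A\subset\mathbb Z_m$ be such that $A-A$ contains no non-zero square. We prove that $|A|\ll_\varepsilon m^{7/8+\varepsilon}$. The best previous bound valid for all squarefree $m$ was $O(m^{1-c})$ with $c<10^{-3800}$. The same exponent holds for $k$-th powers for every $k$, and it suffices to forbid directed triangles of such differences. We also give a version for arbitrary moduli.

## 1. Introduction

Ruzsa [R] used subsets of $\mathbb Z_m$ with no square differences to construct large sets of integers with the same property. He conjectured that such a set $A$ has at most $m^{1/2}$ elements when $m$ is squarefree. The following bounds are known for squarefree $m$ with $n$ prime factors.

* Matolcsi and Ruzsa [MR] proved $|A|\le m^{1/2}$ when all prime factors are $1\bmod 4$, and $|A|\le me^{-c\sqrt{\log m}}$ in general.
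* Gabdullin [G] proved $|A|\le m^{1/2}(3n)^{3n/2}$. This is trivial once $n\ge(\frac13+o(1))\log m/\log\log m$. For all squarefree $m$ he obtained $|A|\le me^{-c\log m/\log\log m}$.
* Ford and Gabdullin [FG] refined this method and obtained $|A|=o(m^{1/2})$ for almost all $m$.
* After work of Green and Sawhney [GS], a 2026 preprint of OpenAI [O] proved that square-difference-free subsets of $\{1,\dots,N\}$ have size $O(N^{1-c})$. This implies $|A|\ll m^{1-c}$, to my knowledge the only previous power saving for all squarefree $m$. There $c$ is a small constant divided by $(24!)^{161}>10^{3800}$.

**Theorem 1.** *If $m$ is squarefree, $A\subset\mathbb Z_m$, and $A-A$ contains no non-zero square, then $|A|\ll_\varepsilon m^{7/8+\varepsilon}$ for every $\varepsilon>0$.*

This follows at once from a more general result.

**Theorem 2.** *For every $k\ge2$ and $0<\varepsilon<1/8$ there is $p_0$ with the following property. Let $m$ be any positive integer. Suppose that $A\subset\mathbb Z_m$ contains no three distinct elements $x,y,z$ for which $y-x$, $z-y$ and $x-z$ are all $k$-th powers in $\mathbb Z_m$. Then*
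$$|A|\le 2m\prod_{p^e\| m,\ p\ge p_0}p^{-(1/8-\varepsilon)\lceil e/k\rceil}.$$

For example, when $k=2$ we get $|A|\le 2m^{15/16+\varepsilon}$ for every $m$, squarefree or not, with no prime factor below $p_0$. We do not reach Ruzsa's conjectured exponent $1/2$; see the remark at the end.

**Method and credit.** We count $d$-tuples from $A$, where $d$ is a large constant, weighted by a product of one kernel for each prime. Each kernel is supported on tuples containing a triangle of $k$-th power differences. To apply Cauchy–Schwarz, the kernel must be nearly positive semidefinite across a family of reflections. This forces us to add correction terms in which some variables coincide.

This use of reflection positivity comes from [O], as do the indexing by a power of a symmetric group and the majority rule with marked factors in §4. The folding argument goes back to [FILS] and [CL]. In [O], one correction ties together a constant proportion of the $d$ variables at the cost of a bounded power of $p$, so the final saving is $O(1/d)$.

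Our main new ingredient is Proposition 7, a kernel in which *each single coincidence* costs almost $p^{-1/8}$. As a result, $d$ cancels from the exponent. The corrections are character sums over graphs with extra summation variables. We factor them across minimum vertex separators, an idea from sum-of-squares lower bounds [B+], and we weight them using Lovász's homomorphism counts [L]. The only results we quote are Weil's bound and Menger's theorem.

**Parameters.** Fix $k$ and $\varepsilon$, and put
$$\eta=\varepsilon/5,\qquad h=\lceil 2/\eta\rceil,\qquad a=\tfrac18-\eta,\qquad \beta=a-3\eta,\qquad \gamma=(1-2^{-h})\beta .$$
Then $\gamma\ge\frac18-\varepsilon$. Implied constants depend only on $k$ and $\varepsilon$ unless otherwise indicated. All graphs below have $O(1)$ vertices.

## 2. Character sums over graphs

Let $p$ be a large prime, $\Gamma=(\mathbb F_p^\times)^k$, and $r=[\mathbb F_p^\times:\Gamma]\le k$. Choose real functions $\varphi_1,\dots,\varphi_{r-1}$ on $\mathbb F_p^\times/\Gamma$ which, together with $1$, form an orthonormal basis for the uniform probability measure. Set $\varphi_\nu(0)=0$. For $k=2$ one can take $\varphi_1$ to be the Legendre symbol.

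A *labelled graph* is a simple graph in which each edge has a direction and a label in $\{1,\dots,r-1\}$. Paths and adjacency ignore directions. Given values $z_v\in\mathbb F_p$ at the vertices, an edge $u\to v$ with label $\nu$ has the *edge factor* $\varphi_\nu(z_v-z_u)$. We use two facts.

**(E)** For $z_u\ne z_v$, every bounded function of the coset $(z_v-z_u)\Gamma$ is a linear combination, with bounded coefficients, of $1$ and edge factors on $\{u,v\}$. This applies to a product of two edge factors on this pair. It also applies to $1_\Gamma(z_v-z_u)$, whose constant term is $1/r$.

**(W)** Consider a product of $O(1)$ factors $\varphi_{\nu_j}(\pm(z-y_j))$ in which some value $y_j$ occurs exactly once. Its sum over $z\in\mathbb F_p$ is $O(\sqrt p)$, even if $O(1)$ values of $z$ are omitted.

Fact (W) follows from Weil's bound [LN, Theorem 5.41], because each $\varphi_\nu$ is a combination of non-trivial characters.

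**Lemma 3.** *Let $U$ be a set of non-isolated vertices of a labelled graph. Fix distinct values at the other vertices. Then the sum of the product of all edge factors, over the injective extensions of this assignment, is $O(p^{7|U|/8})$.*

*Proof.* Cover the graph induced on $U$ by the least possible number $q$ of vertex-disjoint paths.

Suppose that $q\ge|U|/4$. Choose one endpoint of each path. By minimality these $q$ vertices are independent. After fixing all other values, we must bound a sum of $\prod_{i\le q}f_i(z_i)$ over distinct $z_i$, where $f_i=O(1)$ and $\sum_z f_i(z)=O(\sqrt p)$ by (W). Remove the distinctness condition by inclusion–exclusion over partitions of $\{1,\dots,q\}$. A singleton class contributes $O(\sqrt p)$ and a larger class contributes $O(p)$. The sum is therefore $O(p^{q/2})$, and we have saved a factor $p^{q/2}\ge p^{|U|/8}$.

Suppose instead that $q<|U|/4$. Cut each path into consecutive triples and a remainder of at most two vertices. This gives disjoint stars, each with one or two leaves. Let $X$ be the set of leaves and $Y$ the set of centres. Then $|X|\ge\frac23(|U|-q)\ge|U|/2$.

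Fix the values outside $X\cup Y$. The remaining sum has the form
$$T=\sum_{z\in\mathbb F_p^X}b(z)\sum_{y\in\mathbb F_p^Y}b'(y)\prod_{v\in X}f_v(z_v;y).$$
Here $b$ and $b'$ are bounded and supported on injective tuples. The function $f_v$ is the product of the edge factors between $v$ and $Y$, set to zero if $z_v$ is an entry of $y$. By Cauchy–Schwarz,
$$T^2\ll p^{|X|}\sum_{y,y'\text{ injective}}\ \prod_{v\in X}\Big|\sum_{z\in\mathbb F_p}f_v(z;y)f_v(z;y')\Big|.$$
There are $O(p^{2|Y|-j})$ pairs for which exactly $j$ entries of $y$ occur in $y'$. For such a pair, (W) applies to all but at most $2j$ leaves, so the product is $O(p^{|X|/2+j})$. Hence $T\ll p^{|X|+|Y|-|X|/4}$, and again we have saved at least $p^{|U|/8}$. ∎

## 3. Cuts and diagrams

### 3.1 Cuts

Let $W=S_3^{\,4h+1}$ and $d=|W|$. A *cut* is specified by a factor $i$ and an ordered pair of distinct symbols $b,b'\in\{1,2,3\}$. It consists of the transposition $\theta=(b\,b')$ in factor $i$, acting on $W$ on the left, and the sets
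$$L=\{w\in W: w_i^{-1}(b)<w_i^{-1}(b')\},\qquad R=\theta L=W\setminus L.$$
A subset of $W$ is *crossing* if it meets both $L$ and $R$.

A *panel* of colour $s$ is a pair $\{w,ws\}$, where $s$ is $(1\,2)$ or $(2\,3)$ in one factor. Every crossing panel has the form $\{w,\theta w\}$. The set $L$ is connected by the panels contained in it, since its image in factor $i$ consists of three consecutive vertices of the hexagon $S_3$.

Given a cut, we write $z\in\mathbb F_p^W$ as $(x,y)$, where $x=(z_w)_{w\in L}$ and $y=(z_{\theta w})_{w\in L}$. A real function on $\mathbb F_p^W$ then becomes a square matrix. We call the function *positive for the cut* if this matrix is symmetric and positive semidefinite.

For a partition $\pi$ of $W$, put $g(\pi)=d-|\pi|$ and
$$\omega_\pi(z)=p^{(1-\beta)g(\pi)}\,1[z\text{ is constant on each block of }\pi].$$
The mean of $\omega_\pi$ is $p^{-\beta g(\pi)}$.

### 3.2 Diagrams

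A *diagram* $\tau$ is a labelled graph whose vertices are the blocks of a partition $\pi(\tau)$ of $W$, together with some *hidden* vertices. No hidden vertex may be isolated. Diagrams are taken up to renaming of hidden vertices, and a partition is regarded as a diagram without edges.

Write $v(\tau)$ for the number of vertices, $u(\tau)$ for the number of hidden vertices, and $g(\tau)=g(\pi(\tau))$. For $z\in\mathbb F_p^W$ define
$$Z_\tau(z)=p^{(1-a)(d-v(\tau))}\sum\ \prod(\text{edge factors}).$$
The sum runs over the injective assignments of values to the vertices in which the block containing $w$ has value $z_w$, for each $w\in W$. Since $1-a=\frac78+\eta$, Lemma 3 gives
$$p^{3\eta g(\tau)}|Z_\tau|\ll p^{-\eta u(\tau)}\,\omega_{\pi(\tau)}.\tag{1}$$

### 3.3 Splittings and halves

Fix a cut. A *splitting* of $\tau$ is a decomposition $V_L\sqcup S\sqcup V_R$ of its vertices, together with an ordering of $S$, such that:

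* no edge joins $V_L$ to $V_R$;
* no block in $V_L$ meets $R$, and no block in $V_R$ meets $L$;
* $|S|$ is as small as possible subject to these conditions.

All crossing blocks lie in $S$. Let $t$ denote the number of non-crossing blocks in $S$.

By Menger's theorem there are $|S|$ vertex-disjoint paths, possibly of length zero, from blocks meeting $L$ to blocks meeting $R$. Each contains exactly one vertex of $S$. It lies in $V_L$ before that vertex and in $V_R$ after it.

A *half* $\mathcal A$ is a labelled graph with an ordered set $S$ of boundary vertices and a map from $L$ to its vertices. Vertices in the image of this map are called *marked*. We require:

* no edge has both ends in $S$, and no unmarked vertex is isolated;
* there are $|S|$ vertex-disjoint paths from marked vertices to $S$.

These paths can be shortened so that each contains only one marked vertex. Consequently, *changing edges between marked vertices, not both in $S$, turns a half into a half.*

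A splitting has a left half $\mathcal A$. Its vertices are $V_L\cup S$, its edges are those meeting $V_L$, and each $w\in L$ is mapped to its block. The Menger paths show that the requirements hold. The right half $\mathcal B$ is defined in the same way on $V_R\cup S$, with $w\in L$ mapped to the block of $\theta w$. The splitting is *symmetric* if $S$ spans no edge and $\mathcal A\cong\mathcal B$. Isomorphisms of halves must respect the order of $S$ and the map from $L$.

The *double* $D\mathcal A$ of a half is the diagram obtained by gluing two copies of $\mathcal A$ along $S$. Its blocks are determined by placing $w\in L$ at its vertex in the first copy and $\theta w$ at the same vertex in the second. This gluing is a symmetric splitting of $D\mathcal A$, because the doubled paths show that $|S|$ is minimal.

For the two halves of any splitting of $\tau$, counting vertices and blocks gives
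$$v(D\mathcal A)+v(D\mathcal B)=2v(\tau),\qquad g(D\mathcal A)+g(D\mathcal B)=2g(\tau)+t.\tag{2}$$
For the second identity, note that a non-crossing block in $S$ gives one block in one double and a hidden vertex in the other. Every other block gives two blocks in total.

For $x\in\mathbb F_p^L$ and $s\in\mathbb F_p^S$, let $F_{\mathcal A}(x,s)$ be the sum of the product of the edge factors of $\mathcal A$, over injective assignments consistent with $x$ and $s$. The *form* of a splitting is
$$Q(x,y)=p^{(1-a)(d-v(\tau))}\sum_s\mu(s)F_{\mathcal A}(x,s)F_{\mathcal B}(y,s),$$
where $\mu(s)=O(1)$ is the product of the edge factors inside $S$. Write $P_{\mathcal A}$ for the form of the above splitting of $D\mathcal A$. It is positive for the cut.

**Lemma 4.** *The form of a splitting of $\tau$ satisfies*
$$Q=Z_\tau+\sum O(p^{-j/2})Z_\sigma .$$
*The sum has $O(1)$ terms, with coefficients independent of $z$. In each term $j\ge1$, and*
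$$v(\sigma)<v(\tau),\qquad g(\sigma)\ge g(\tau),\qquad u(\sigma)\ge u(\tau)-3j.$$
*The partition $\pi(\sigma)$ is coarser than $\pi(\tau)$, with the same restrictions to $L$ and to $R$.*

*Proof.* The form $Q$ sums over assignments that are injective on $V_L\cup S$ and on $V_R\cup S$. The coincidences of such an assignment form a matching between $V_L$ and $V_R$. The empty matching gives $Z_\tau$.

For a matching of size $j\ge1$, merge the matched pairs. This creates no loops. Expand any double edges using (E). In each resulting graph, delete the isolated hidden vertices, say $b$ of them, to obtain a diagram $\sigma$. Summing over their values gives a constant factor of at most $p^b$.

We claim that $b\le 2j$. An edge incident to an unmatched vertex of $V_L\cup V_R$ is never doubled, so it survives. A deleted vertex is therefore either one of the $j$ merged vertices or a hidden vertex of $S$. In the second case, its predecessor on its Menger path must be matched. The paths are disjoint, so this happens at most $j$ times.

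The coefficient of $Z_\sigma$ is thus
$$O(p^{-(1-a)(j+b)+b})=O(p^{-(1-3a)j})=O(p^{-j/2}).$$
The remaining assertions are immediate from the construction. ∎

### 3.4 A strictly convex potential

**Lemma 5.** *There is a $W$-invariant function $\Phi=O(1)$, from diagrams with at most $2(d+h)$ vertices to the non-negative integers, with the following properties.*

1. *If $\tau$ has an edge but no hidden vertex, then $\Phi(\tau)<\Phi(\pi(\tau))$.*
2. *If $v(\tau)\le d+h$, then every non-symmetric splitting of $\tau$, for any cut, satisfies $2\Phi(\tau)<\Phi(D\mathcal A)+\Phi(D\mathcal B)$.*

*Proof.* Encode $\tau$ as an edge-coloured digraph $\hat\tau$. Its vertices are the elements of $W$, the panels, and the vertices of $\tau$. It has three kinds of edges, using disjoint sets of colours:

* the edges of $\tau$, coloured by their labels;
* an edge from each $w$ to each panel containing it, with the colour of that panel;
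* an edge from each $w$ to its block.

Let $N=O(1)$ bound the number of vertices of these digraphs. For an edge-coloured digraph $X$ put $\Phi(X)=\sum_T\hom(X,T)$. Here $T$ runs over the isomorphism classes of digraphs with these colours and at most $N$ vertices, each colour being an arbitrary binary relation. Set $\Phi(\tau)=\Phi(\hat\tau)$. This is $W$-invariant.

If $X$ has at most $N$ vertices, adding edges to $X$ strictly decreases $\Phi(X)$. Indeed, no term increases, and the term $T=X$ loses the identity map. This proves (1).

For (2), encode the two halves in the same way as digraphs $X$ and $Y$, using $L$ and the panels meeting $L$. Both contain the set $\Sigma$ consisting of $S$ and the crossing panels. Write $\circ$ for gluing along $\Sigma$. Then $X\circ X$ and $Y\circ Y$ encode the doubles, while $X\circ Y$ is $\hat\tau$ with the edges inside $S$ removed. If $\hom_\iota$ counts homomorphisms extending $\iota:\Sigma\to T$, then
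$$\Phi(X\circ X)+\Phi(Y\circ Y)-2\Phi(X\circ Y)=\sum_{T,\iota}\big(\hom_\iota(X,T)-\hom_\iota(Y,T)\big)^2.$$
So (2) holds unless $S$ spans no edge and all these squares vanish. We show that in this case the splitting is symmetric.

Classify homomorphisms by their images and induct on $T$. This shows that $X$ and $Y$ have equally many homomorphisms extending $\iota$ that are surjective on the vertices and edges of $T$. Taking $T=X$ and $T=Y$ gives surjections in both directions fixing $\Sigma$. Hence there is an isomorphism $X\to Y$ fixing $\Sigma$.

This isomorphism fixes each element of $L$ that lies in a crossing panel. If it fixes $w$, then it fixes each panel containing $w$, and so it fixes the neighbours of $w$ in $L$. By connectedness it fixes all of $L$. Thus $\mathcal A\cong\mathcal B$. ∎

### 3.5 Folding

The *fold* of a family $(A_w)_{w\in W}$ along a cut keeps $A_w$ for $w\in L$ and replaces $A_{\theta w}$ by $A_w$.

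The *fold* $\pi^L$ of a partition $\pi$ has the blocks $B$ and $\theta B$ for each block $B\subset L$. It also has the block $(B\cap L)\cup\theta(B\cap L)$ for each crossing block $B$. Define $\pi^R$ by exchanging $L$ and $R$. Folding preserves the refinement order. The partitions $\pi^L$ and $\pi^R$ are the doubles for the splitting of $\pi$, in which $S$ is the set of crossing blocks.

Call $\pi$ *regular* if every fold fixes it. A regular partition is $W$-invariant, and each block crossing a cut is invariant under the corresponding $\theta$. Let $J(\pi)$ be the set of factors in which two elements of some block differ. Call a regular $\pi$ *small* if $|J(\pi)|\le h$. The partition $\pi_*$ into singletons is regular and small.

**Lemma 6.**

1. *There is a fixed finite sequence of cuts whose folds make every family constant and every partition regular.*
2. *If $\pi$ is regular and not small, then $\beta g(\pi)\ge\gamma d$.*

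*Proof.* If $\pi$ is not regular, Lemma 5 gives a fold that increases $\Phi$. So some sequence of folds makes $\pi$ regular, after which it never changes. Treating the finitely many partitions in turn gives one sequence that works for all of them.

Now append, in each factor, the cuts for the pairs $(1,2),(2,3),(1,2)$. These three comparisons sort every permutation of three symbols, so the resulting family is constant.

For (2), invariance implies that every block crosses some cut in each factor $i\in J(\pi)$. The block is then invariant under $|J(\pi)|$ transpositions in distinct factors, so it has at least $2^{|J(\pi)|}$ elements. Hence $g(\pi)\ge(1-2^{-h})d$. ∎

## 4. The kernel

Let $c\in S_3$ be a 3-cycle, and put $\rho=(c,\dots,c)\in W$.

**Proposition 7.** *Let $\pi_0$ be a small regular partition, and let $p$ be sufficiently large. There is a function $\kappa=\kappa_{\pi_0}:\mathbb F_p^W\to[0,\infty)$ with the following properties.*

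* **(a)** *If $\kappa(z)\ne0$, then $z$ is constant on the blocks of $\pi_0$, and $z_{w\rho}-z_w\in\Gamma$ for all $w$.*
* **(b)** *The mean of $\kappa$ is $p^{-\beta g(\pi_0)}$.*
* **(c)** *For every cut there is a function $\kappa'$, positive for that cut, with $|\kappa-\kappa'|\ll p^{-2}\sum_\pi\omega_\pi$ pointwise.*

### 4.1 Construction

For a set $J$ of at most $2h$ factors, define a set of *arcs*
$$H_J=\big\{(w,w')\in W^2:\ \#\{i\notin J: w'_i\ne w_ic\}\le 2h-|J|\big\}.$$
A *$J$-fibre* is a class of elements of $W$ that agree outside $J$. The following facts are immediate.

* $H_J$ is invariant under left multiplication and contains every pair $(w,w\rho)$.
* Whether $(w,w')\in H_J$ depends only on the $J$-fibres of $w$ and $w'$.
* $H_{J'}\subset H_J$ whenever $J\subset J'$.

Also, $H_J$ has no loops and no pair of opposite arcs. Indeed, an arc has $w'_i=w_ic$ in at least $2h+1$ of the $4h+1$ factors, and $c^2\neq1$.

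Let $1_J(z)$ be the indicator that $z_{w'}-z_w\in\Gamma$ for all $(w,w')\in H_J$. Put $J_0=J(\pi_0)$. Call a pair $(\tau,J)$ *compatible* if:

* $J\supset J_0$ and $|J\setminus J_0|\le h$;
* $\pi(\tau)$ is coarser than $\pi_0$, and each of its blocks lies in a $J$-fibre;
* no edge of $\tau$ joins two blocks that are joined by an arc of $H_J$.

Call it *admissible* if, in addition, $u(\tau)<h$ and $|J\setminus J_0|<h$. Let $K$ be a large constant, chosen in terms of $k$ and $\varepsilon$ before $p$. Define
$$\lambda(\tau,J)=K^{\Phi(\tau)}p^{\eta(3g(\tau)-|J\setminus J_0|)},\qquad \kappa=\sum_{(\tau,J)\text{ admissible}}\lambda(\tau,J)\,Z_\tau\,1_J .$$
This function is $W$-invariant and satisfies (a). In the rest of this section, dependence of implied constants on $K$ is shown explicitly.

### 4.2 Non-negativity and mean

Group the terms by $J$ and $\pi=\pi(\tau)$. Each non-empty group includes the edgeless diagram $\pi$. All its terms vanish unless the level sets of $z$ are exactly the blocks of $\pi$.

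Relative to the edgeless term, a term with hidden vertices has size $O_K(p^{-\eta})$ by (1). Any other term has relative size $O(1/K)$ by Lemma 5(1). So for large $K$, and then large $p$, each group is at least half its edgeless term. In particular,
$$\kappa\ge\tfrac12p^{3\eta g(\pi_0)}Z_{\pi_0}1_{J_0}\ge0 .$$

The arcs of $H_{J_0}$ impose no condition within a block of $\pi_0$, and at most one condition on each pair of blocks. Choose distinct values for the blocks one at a time. By (E) and (W), there are $\gg p$ valid choices at each step. Hence the mean of $\kappa$ is $\gg p^{-\beta g(\pi_0)}$.

Multiplying $\kappa$ by a positive factor $O(1)$ therefore gives (b). It remains to prove (c) for the unnormalised $\kappa$.

### 4.3 The function $\kappa'$

Fix a cut in factor $i$. Let $1_J^L(x)$ be the indicator for the arcs of $H_J$ inside $L$, and put $I_J(x,y)=1_J^L(x)1_J^L(y)$.

Let $\mathcal P$ be the set of pairs $(\mathcal A,J)$ such that $\mathcal A$ is a half with at most $d+h$ vertices, taken up to isomorphism, and $(D\mathcal A,J)$ is compatible. Define
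$$\kappa'=\kappa+\sum_{\substack{(\mathcal A,J)\in\mathcal P\\ (D\mathcal A,J)\text{ not admissible}}}\lambda(D\mathcal A,J)\,I_J\,P_{\mathcal A}.$$
By Lemma 4, the bound (1) and the inequality $3\eta\le\frac12$, each added term has absolute value
$$\ll_K p^{-\eta(u(D\mathcal A)+|J\setminus J_0|)}\sum_\pi\omega_\pi\le p^{-2}\sum_\pi\omega_\pi .$$
The matrix $\kappa'$ is symmetric, so it remains to show that it is positive semidefinite.

Fix $f:\mathbb F_p^L\to\mathbb R$. Using counting measure throughout, put
$$f_{\mathcal A,J}(s)=p^{(1-a)(d-v(D\mathcal A))/2}\sum_xf(x)1_J^L(x)F_{\mathcal A}(x,s),$$
$$\mathcal E=\sum_{(\mathcal A,J)\in\mathcal P}\lambda(D\mathcal A,J)\,\|f_{\mathcal A,J}\|_2^2.$$
If $Q$ is the form of a splitting with halves $\mathcal A$ and $\mathcal B$, then (2) and Cauchy–Schwarz give
$$\langle f,(I_JP_{\mathcal A})f\rangle=\|f_{\mathcal A,J}\|_2^2,\qquad |\langle f,(I_JQ)f\rangle|\ll\|f_{\mathcal A,J}\|_2\,\|f_{\mathcal B,J}\|_2.\tag{3}$$
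Products such as $I_JQ$ are pointwise.

### 4.4 Expanding $\kappa$ into forms

Let $(\tau,J)$ be admissible, and work on the support of $Z_\tau$. Consider a crossing arc with an end in a crossing block. Moving that end within its block to the other side gives an arc of $H_J$, because the block lies in a $J$-fibre. So the condition for the original arc is already implied by $I_J$.

Every other crossing arc joins a block inside $L$ to a block inside $R$. By compatibility, $\tau$ has no edge on such a pair of blocks. If there are $b$ such pairs, (E) gives
$$Z_\tau1_J=I_J\Big(r^{-b}Z_\tau+\sum_{F\ne\varnothing}O(1)\,Z_{\tau+F}\Big).$$
Here $F$ runs over sets of new labelled edges on these pairs. Every splitting of $\tau+F$ has $t\ge1$, because $S$ must contain an end of each new edge.

Now use Lemma 4 repeatedly to replace every $Z$ by forms. The process terminates because the number of vertices drops. When replacing the term $r^{-b}Z_\tau$, average over all splittings of $\tau$. This writes $\kappa$ as a sum of $O(1)$ terms of two kinds.

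**Main terms.** For each admissible $(\tau,J)$ and each splitting of $\tau$ with $t=0$, there is a term $c'\lambda(\tau,J)I_JQ$, where $1\ll c'\le1$.

**Error terms.** Every other term comes from a splitting of some diagram $\sigma$ with $g(\sigma)\ge g(\tau)$, and it either has $t\ge1$ or carries an extra factor $p^{-1/2}$. In both cases it can be written as
$$O_K\big(p^{\eta(3g(\sigma)+3t/2-3/2-|J\setminus J_0|)}\big)\,I_J\,Q.\tag{4}$$
Moreover, $v(\sigma)\le d+h$, and $\pi(\sigma)$ is coarser than $\pi_0$. The intersection of each block of $\sigma$ with $L$ lies in a $J$-fibre, and so does its intersection with $R$.

In both kinds of term, the partitions of the two doubles are coarser than $\pi_0$. Indeed, they are coarser than the folds of a partition coarser than $\pi_0$, and $\pi_0$ is regular.

### 4.5 Main terms

The symmetric splittings contribute non-negatively to $\langle f,\kappa'f\rangle$. They include the gluing of $D\mathcal A$ for every $(\mathcal A,J)\in\mathcal P$ with $(D\mathcal A,J)$ admissible. Together with the terms added in §4.3, they contribute at least $c_0\mathcal E$, where $c_0>0$ is independent of $K$ and $p$.

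Next consider a non-symmetric splitting with $t=0$. If $\tau$ has a crossing block, then $i\in J$. So the blocks of both doubles lie in $J$-fibres. The edge condition is inherited from $\tau$, and hence $(\mathcal A,J),(\mathcal B,J)\in\mathcal P$. By (2) and Lemma 5(2),
$$\lambda(\tau,J)^2\le K^{-1}\lambda(D\mathcal A,J)\,\lambda(D\mathcal B,J).$$
By (3), this term contributes $O(K^{-1/2}\mathcal E)$.

### 4.6 Error terms

Consider a term (4) with halves $\mathcal A$ and $\mathcal B$, and put $J'=J\cup\{i\}$. We claim that
$$\|f_{\mathcal A,J}\|_2\ll\sum_{\mathcal A'}\|f_{\mathcal A',J'}\|_2,\tag{5}$$
where $(\mathcal A',J')\in\mathcal P$ and each $\mathcal A'$ differs from $\mathcal A$ only in edges between marked vertices.

To prove this, write $1_J^L=1_{J'}^L1_J^L$. On the support of $F_{\mathcal A}$, the second factor is a product of conditions on pairs of distinct marked vertices. For each pair of marked vertices, multiply its condition, if any, by its edge factor, if any. There are three cases.

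* If the pair is joined by an arc of $H_{J'}$, this product is constant on the support of $1_{J'}^L$.
* Otherwise, if both vertices lie in $S$, it is a bounded function of $s$, and can be discarded when bounding the norm.
* In the remaining case, expand it using (E).

This produces halves $\mathcal A'$ with no edge on any pair joined by an arc of $H_{J'}$. The blocks of $D\mathcal A'$ lie in $J'$-fibres, because $\theta$ changes only coordinate $i$. Also $|J'\setminus J_0|\le h$. Thus $(\mathcal A',J')\in\mathcal P$, which proves (5). The same argument applies to $\mathcal B$.

By (2), $g(D\mathcal A')+g(D\mathcal B')=2g(\sigma)+t$. Since $|J'|\le|J|+1$, the coefficient in (4) is
$$\ll_K p^{-\eta/2}\big(\lambda(D\mathcal A',J')\,\lambda(D\mathcal B',J')\big)^{1/2}.$$
By (3) and (5), the term contributes $O_K(p^{-\eta/2}\mathcal E)$.

Altogether,
$$\langle f,\kappa'f\rangle\ge\big(c_0-O(K^{-1/2})-O_K(p^{-\eta/2})\big)\mathcal E\ge0$$
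when $K$, and then $p$, is large enough. This proves Proposition 7. ∎

## 5. Proof of Theorem 2

Write $m=m_0m_1$, where $m_0$ is the part of $m$ composed of primes below $p_0$. Each fibre of $A$ over $\mathbb Z_{m_0}$ is a subset of $\mathbb Z_{m_1}$ satisfying the hypothesis. We may therefore assume that every prime factor of $m$ is at least $p_0>k$. We may also assume that $\alpha=|A|/m>0$.

### 5.1 An extremal problem

Let $q=p^e\|m$. For $G:\mathbb F_p^W\to\mathbb R$ and an integer $j\ge0$ with $kj<e$, define a function on $\mathbb Z_q^W$ by
$$G^{[j]}(z)=\begin{cases}p^{(k-\gamma)dj}\,G(z/p^{kj}\bmod p)&\text{if }z\equiv0\pmod{p^{kj}},\\0&\text{otherwise.}\end{cases}$$
Its mean is $p^{-\gamma dj}$ times that of $G$. The *local kernels* at $q$ are the following non-negative functions:

* $\omega_\pi^{[j]}$, for any partition $\pi$;
* $\kappa_\pi^{[j]}$, for any small regular partition $\pi$;
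* $\Delta(z)=p^{-\gamma d\lceil e/k\rceil}q^d\,1[z=0]$.

A *state* consists of a translate $A_w$ of $A$ for each $w\in W$, and a local kernel $G_q$ for each prime power $q\|m$. Its *value* is
$$\Lambda=\mathbb E_{z\in\mathbb Z_m^W}\prod_{w\in W}1_{A_w}(z_w)\prod_qG_q(z\bmod q).$$
Let $M$ be the maximum value over the finitely many states. Taking every $G_q=\omega_{\pi_*}^{[0]}=1$ shows that
$$M\ge\alpha^d.\tag{6}$$

### 5.2 Folding a nearly extremal state

To fold a state, fold the family $(A_w)$ and replace each $\omega_\pi^{[j]}$ by $\omega_{\pi^L}^{[j]}$. Leave the other kernels unchanged. Let
$$\xi=\prod_{p\ge p_0}(1+Cp^{-2})-1,$$
where $C$ is a sufficiently large constant. Then $\xi\to0$ as $p_0\to\infty$.

**Claim.** *If a state has value at least $(1-\delta)M$, then each of its folds has value at least $(1-2\delta-4\xi)M$.*

*Proof.* Fix a cut. In any state, replace each $\kappa_\pi^{[j]}$ by $(\kappa'_\pi)^{[j]}$, and call the new value $\Lambda'$. Expand the product in the differences $\kappa'_\pi-\kappa_\pi$, and bound these using Proposition 7(c). All the other factors are non-negative, and each resulting average is the value of a state. Hence
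$$|\Lambda'-\Lambda|\le\xi M.\tag{7}$$

After this replacement, each local factor has the form $\langle\mathbf u(x),\mathbf v(y)\rangle$, and its two folds are $\langle\mathbf u(x),\mathbf u(y)\rangle$ and $\langle\mathbf v(x),\mathbf v(y)\rangle$. For $\kappa'_\pi$ and $\Delta$, this follows from positivity. For $\omega_\pi$, sum over the values of the crossing blocks and use $g(\pi^L)+g(\pi^R)=2g(\pi)$. The operation $G\mapsto G^{[j]}$ preserves this property. The factor $\prod_w1_{A_w}(z_w)$ has it too.

Let $\Lambda_L$ and $\Lambda_R$ be the values of the two folded states. Taking tensor products and applying Cauchy–Schwarz gives $(\Lambda')^2\le\Lambda'_L\Lambda'_R$, where both factors on the right are non-negative. We may assume that $\delta+\xi\le1$. Using (7) and $\Lambda_R\le M$, we obtain
$$\frac{\Lambda_L}{M}\ge\frac{(1-\delta-\xi)^2}{1+\xi}-\xi\ge1-2\delta-4\xi.\qquad∎$$

### 5.3 Replacing regular partitions

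Suppose that a local kernel $G$ is pointwise at most an average of translates of another local kernel $G'$. Then we can replace $G$ by $G'$ without decreasing the value of the state. To do so, choose the best translate and transfer the translation to the sets $A_w$ by the Chinese remainder theorem.

We show that, for regular $\pi$, this allows us to replace $\omega_\pi^{[j]}$ by a kernel of type $\kappa$ or by $\Delta$.

Suppose first that $\pi$ is small. By Proposition 7(a) and (b), the average of the translates of $\kappa_\pi$ by vectors constant on the blocks of $\pi$ is exactly $\omega_\pi$. So we may replace $\omega_\pi^{[j]}$ by $\kappa_\pi^{[j]}$.

Suppose next that $\pi$ is not small. By Lemma 6(2), $\omega_\pi^{[j]}$ has mean at most $p^{-\gamma d(j+1)}$. It is constant on the cosets of the subgroup $(p^{k(j+1)}\mathbb Z_q)^W$. Let $G'$ be the multiple of the indicator of this subgroup that has mean $p^{-\gamma d(j+1)}$. Then $\omega_\pi^{[j]}$ is at most an average of translates of $G'$.

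If $k(j+1)\ge e$, then $G'=\Delta$. Otherwise $G'=\omega_{\pi_*}^{[j+1]}$, which we may replace in turn by $\kappa_{\pi_*}^{[j+1]}$.

### 5.4 Conclusion

Start from a state of value $M$ and perform three steps.

1. Apply the folds of Lemma 6(1). All partitions become regular.
2. Use §5.3 to make every local kernel either of type $\kappa$ or equal to $\Delta$.
3. Apply the folds of Lemma 6(1) again. The kernels do not change, and all the $A_w$ become equal to one translate $A'$ of $A$.

The number of folds depends only on $\varepsilon$. By the Claim, if $p_0$ is large enough, the final state has value at least $M/2>0$.

Choose $z\in(A')^W$ at which all the final kernels are non-zero, and fix $w\in W$. Since $\rho^3=1$, we may consider the three cyclic differences of $z_w,z_{w\rho},z_{w\rho^2}$.

* At a prime power with kernel $\Delta$, all three differences are zero.
* At a prime power with kernel $\kappa_\pi^{[j]}$, each is $p^{kj}$ times a unit that is a $k$-th power modulo $p$. By Hensel's lemma, and since $kj<e$, each is a non-zero $k$-th power modulo $p^e$.

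Thus all three differences are $k$-th powers modulo $m$. If any kernel of type $\kappa$ occurred, the three elements would be distinct, contrary to the hypothesis on $A$. So every final kernel is $\Delta$, and the final value is at most $\prod_{p^e\|m}p^{-\gamma d\lceil e/k\rceil}$. With (6), this gives
$$\alpha^d\le M\le2\prod_{p^e\|m}p^{-\gamma d\lceil e/k\rceil}.$$
Taking $d$-th roots and using $\gamma\ge\frac18-\varepsilon$ proves Theorem 2, and hence Theorem 1. ∎

**Remark.** The saving $1/8$ comes from Lemma 3. That lemma cannot hold with a saving greater than $1/4$: for $k=2$, the sum over a 4-cycle of hidden vertices has absolute value $p(p-1)(p-3)$. So a sharper version of that lemma would not by itself give the exponent $1/2$.

## References

[B+] B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra and A. Potechin, *A nearly tight sum-of-squares lower bound for the planted clique problem*, SIAM J. Comput. 48 (2019).

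[CL] D. Conlon and J. Lee, *Finite reflection groups and graph norms*, Adv. Math. 315 (2017).

[FG] K. Ford and M. R. Gabdullin, *Sets whose differences avoid squares modulo m*, Proc. Amer. Math. Soc. 149 (2021), 3669–3682.

[FILS] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, *Phase transitions and reflection positivity I*, Comm. Math. Phys. 62 (1978).

[G] M. R. Gabdullin, *Sets avoiding squares in $\mathbb Z_m$*, arXiv:1610.04885.

[GS] B. Green and M. Sawhney, *New bounds for the Furstenberg–Sárközy theorem*, arXiv:2411.17448.

[L] L. Lovász, *Operations with structures*, Acta Math. Acad. Sci. Hungar. 18 (1967).

[LN] R. Lidl and H. Niederreiter, *Finite Fields*, 2nd ed., Cambridge University Press, 1997.

[MR] M. Matolcsi and I. Z. Ruzsa, *Difference sets and positive exponential sums II*; results as quoted in [G] and [FG].

[O] OpenAI, *A power saving for square-difference-free sets*, preprint, 24 September 2026, github.com/openai/math.

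[R] I. Z. Ruzsa, *Difference sets without squares*, Period. Math. Hungar. 15 (1984), 205–209.
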